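\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\MM}{\mathrm{MM}^{++}}
\newcommand{\Coll}{\mathrm{Coll}}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\rest}{\mathbin{\upharpoonright}}

\begin{document}
\title{Martin's Maximum$^{++}$, $\Sigma^2_1$ Absoluteness\\ and Well-Orders of the Reals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assuming a proper class of extendible cardinals, any two generic extensions which satisfy $\MM$ are shown to agree on all $\Sigma^2_1$ sentences. Under $\MM$ every $\Sigma^2_1$ set of reals is then universally Baire, and so no well-order of the reals is $\Sigma^2_1$.

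After a ${<}\omega_2$-closed Levy collapse, both conclusions extend to all of third-order arithmetic, and even to the theory of $L(\mathcal P(\R))$.
\end{abstract}

\section*{Preface}

How simple can a well-order of the reals be when large cardinals exist? Woodin proved, from a proper class of measurable Woodin cardinals, that all generic extensions satisfying CH have the same $\Sigma^2_1$ theory and have no $\Sigma^2_1$ well-order of the reals (see Larson [2004]).

Abraham and Shelah [1993] marked out two limits of this theorem. First, one more quantifier is too many: small forcing gives CH with a $\Delta^2_2$ well-order. Second, CH cannot simply be dropped. They report Solovay's small forcing for a $\Delta^2_1$ well-order with $2^{\aleph_0}=\aleph_2$, and Shelah's model of Martin's Axiom with such a well-order.

This paper concerns the second limit. Can a forcing axiom take the place of CH in Woodin's theorem? Very strong axioms fail to do so. A well-order which is definable over $H(\omega_2)$ without parameters is compatible with $\mathrm{PFA}^{++}$ (Asper\'o [2007]) and with $\mathrm{MM}^{+\omega}$ (Larson [2008]).

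On the positive side, $\MM$ implies Woodin's axiom $(*)$ (Asper\'o and Schindler [2021]), and so, with large cardinals, it fixes the first-order theory of $H(\omega_2)$. Viale [2016b] showed that a stronger axiom fixes the theory of $L(\mathrm{Ord}^{\omega_1})$ against stationary set preserving forcing which preserves that axiom. These results speak about objects of size $\aleph_1$. As the continuum is $\aleph_2$, they do not reach a single quantifier over sets of reals.

Under $\MM$ we call a formula $\Sigma^2_1$ if it has the form
\[
\exists A\subseteq H(\omega_2)\quad \langle H(\omega_2),\in,A\rangle\models\psi(x),
\]
with $\psi$ first-order. This includes the $\Sigma^2_1$ formulas of third-order arithmetic, and it allows reference to the nonstationary ideal on $\omega_1$.

\begin{thmA}
Assume that there is a proper class of extendible cardinals. Any two set-generic extensions of $V$ which satisfy $\MM$ satisfy the same $\Sigma^2_1$ sentences with real parameters from $V$.
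\end{thmA}

The forcings here are arbitrary, and may collapse $\omega_1$.

\begin{thmB}
Assume $\MM$ and that there are two extendible cardinals. Every set of reals which is $\Sigma^2_1$ in a real parameter is universally Baire and determined. In particular, no such set is a well-order of the reals.
\end{thmB}

$\MM$ alone does not settle third-order arithmetic. It is preserved by ${<}\omega_2$-directed closed forcing, which can create or remove Kurepa trees on $\omega_2$. One Levy collapse supplies what is missing.

\begin{thmC}
Let $\delta_1<\delta$ be extendible and let $\kappa>\delta$ be inaccessible.
\begin{enumerate}
\item The theory of $L(\mathcal P(\R))$ in the extension by $P*\Coll(\omega_2,{<}\kappa)$, with real parameters from $V$, is the same for all $P\in V_{\delta_1}$ which force $\MM$.
\item If $\MM$ holds, then $\Coll(\omega_2,{<}\kappa)$ forces that every set of reals definable in $L(\mathcal P(\R))$ from a real is universally Baire and determined. So it forces that there is no $\Sigma^2_k$ well-order of the reals, for any $k$.
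\end{enumerate}
\end{thmC}

These theorems concern whole generic extensions. They do not assert $\Omega$-completeness in the sense of Koellner and Woodin [2009], which concerns rank initial segments. Nor do we settle whether $\diamondsuit$, or its generic form, gives $\Sigma^2_2$ absoluteness (see Woodin [2002]).

The proofs rest on a property of stationary towers of supercompact height. If $i:V\to N$ is the generic ultrapower, then $i[V_\theta]$ is generic over $N$ for a highly closed poset of elementary submodels. Under $\MM$ this lets a tower absorb any stationary set preserving forcing which follows a shorter tower. Two models of $\MM$ can therefore take turns absorbing each other. Their final ultrapowers have the same $H(\omega_2)$, and have a common extension which is a union of ${<}\omega_2$-closed extensions of either one. Such extensions do not change $\Sigma^2_1$ truth.

Section 1 fixes notation and collects known facts. Section 2 proves the property of towers just mentioned, and Section 3 derives the absorption lemma. Section 4 contains the back-and-forth construction and is the center of the argument. The three theorems are deduced in Section 5.

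Several ideas come from earlier work. The stationary tower, and the use of end-extensions of elementary submodels for $\Sigma^2_1$ absoluteness, are Woodin's. Catching antichains goes back to Foreman, Magidor and Shelah [1988]. Viale [2016a] showed that under $\MM$ a tower absorbs stationary set preserving posets of the ground model, and our Lemma \ref{correct} is close in spirit to the rigidity properties in Viale [2016b]. Tower generics are assembled from pieces inside a Levy collapse in the proof of Woodin's $\Sigma^2_2$ maximality theorem (Ketchersid, Larson and Zapletal [2010]). The rearrangement of collapses in Section 5 follows Solovay's method.

\section{Preliminaries}

We assume throughout that an extendible cardinal exists, and we speak of generic filters over $V$ in the usual way. The letter $n$ stands for $1$ or $2$. A set is \emph{small} if its cardinality, in the model under discussion, is below $\omega_n$.

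For transitive models of ZFC, $M\le_1M'$ means $M\subseteq M'$. The relation $M\le_2M'$ means in addition that the models have the same $\omega_1$, and that stationary subsets of $\omega_1$ in $M$ are stationary in $M'$.

An ordinal $\theta$ is \emph{suitable} if it has cofinality $\omega$ and $V_\theta\models\mathrm{ZFC}$. Every inaccessible cardinal is a limit of suitable ordinals, so these form a proper class. For submodels containing a given cardinal $\lambda$, write $X\sqsubseteq X'$ if $X\subseteq X'$ and $X'\cap V_\eta=X\cap V_\eta$ for all $\eta\in X\cap\lambda$.

Countable cofinality is required for the following lemma.

\begin{lemma}\label{hull}
Let $\theta<\theta'$ be suitable, $\theta\in Y\prec V_{\theta'}$, and $Y\cap V_\theta\subseteq X\prec V_\theta$. Put
\[
Y(X)=\{f(x): f\in Y,\ x\in X\cap\operatorname{dom}f\}.
\]
Then $Y\cup X\subseteq Y(X)\prec V_{\theta'}$ and $Y(X)\cap V_\theta=X$. In particular $X$ is closed under every $F:[V_\theta]^{<\omega}\to V_\theta$ in $Y$.
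\end{lemma}

\begin{proof}
Elementarity follows from the Tarski--Vaught test, since $Y$ contains the required Skolem functions with domain $V_\theta$. Suppose $f(x)\in V_\theta$. As $Y\cap\theta$ is cofinal in $\theta$, there is $\gamma\in Y\cap\theta$ with $x,f(x)\in V_\gamma$. Then $f\cap(V_\gamma\times V_\gamma)\in Y\cap V_\theta\subseteq X$, and so $f(x)\in X$.
\end{proof}

\noindent\textbf{Reductions.}
Suppose $c\in\C$ forces that $\dot g$ is a $V$-generic filter on $\B$. A \emph{reduction} of $(\C,c,\dot g)$ is a condition $q\in\B$ such that no $q'\le q$ is forced by $c$ to lie outside $\dot g$. We use two standard facts.
\begin{enumerate}
\item[(R1)] If $c\Vdash p\in\dot g$, there is a reduction below $p$. Hence, if for every $p'\le p$ we are given a triple with $c\Vdash p'\in\dot g$, then every generic filter through $p$ contains a reduction of one of these triples.
\item[(R2)] Let $g$ be $V$-generic and contain a reduction. In any outer model of $V[g]$ in which $\mathcal P(\B\times\C)^V$ is countable, there is a $V$-generic $k\subseteq\C$ with $c\in k$ and $\dot g^k=g$.
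\end{enumerate}
If (R1) failed, the conditions forced out of $\dot g$ would be dense below $p$. For (R2), the map $r\mapsto c\wedge\|r\in\dot g\|$ is a complete embedding below a reduction, and one takes a generic for the quotient.

\medskip\noindent\textbf{Towers.}
A set $a\subseteq\mathcal P(V_\eta)$ is \emph{stationary} if for every $F:[V_\eta]^{<\omega}\to V_\eta$ some member of $a$ is closed under $F$. For inaccessible $\lambda$, the tower $\T^n_\lambda$ consists of the stationary sets of small subsets of $V_\eta$, for $\omega\le\eta<\lambda$. Put $b\le a$ if $\bigcup a\subseteq\bigcup b$ and $X\cap\bigcup a\in a$ for all $X\in b$. We do not require $\omega_1\subseteq X$ when $n=2$. Thus $\T^1_\lambda\subseteq\T^2_\lambda$, and $\T^2_\lambda$ may collapse $\omega_1$.

A generic $K$ gives an ultrapower $i:V\to N$. Every member of $N$ has the form $i(f)(i[V_\eta])$ with $\eta<\lambda$, and
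\begin{equation}\label{seed}
a\in K\iff i[\textstyle\bigcup a]\in i(a).
\end{equation}

\begin{lemma}\label{reflect}
Let $\lambda$ be supercompact and $\theta>\lambda$ suitable. Let $E$ be a stationary set of small subsets of $V_\theta$, and let $z\subseteq V_\theta$ have size below $\lambda$. There are $\bar\theta<\lambda$ and an elementary $\pi:V_{\bar\theta}\to V_\theta$, with critical point $\beta$ and range $Z\supseteq z$, such that $\pi(\beta)=\lambda$ and
\[
\bar E=\{\bar X\subseteq V_{\bar\theta}:\pi[\bar X]\in E\}
\]
is stationary. If $\lambda$ is extendible, $\beta$ can be taken supercompact.
\end{lemma}

\begin{proof}
Take a suitable $\rho>\theta$. By Magidor [1971] there is an elementary $\pi:V_{\bar\rho}\to V_\rho$, with $\bar\rho<\lambda$, which sends its critical point $\beta$ to $\lambda$ and has $E,z,\theta$ in its range. Then $z$ is included in the range. Also $\pi(\bar X)=\pi[\bar X]$ for small $\bar X$, so $\bar E=\pi^{-1}(E)$ is stationary.

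If $\lambda$ is extendible, take $j:V_{\rho+\omega}\to V_{\rho'+\omega}$ with critical point $\lambda$ and $j(\lambda)>\rho$. Then $j\rest V_\rho$ is such a map for $j(E),j(z),j(\theta)$, and its critical point is ${<}j(\lambda)$-supercompact. Pulling this back makes $\beta$ ${<}\lambda$-supercompact, and hence supercompact.
\end{proof}

Note that $Z\cap V_\lambda=V_\beta$. By (\ref{seed}), in any tower of height above $\bar\theta$, the condition $\bar E$ forces $i[Z]\in i(E)$.

For $X\prec V_\theta$ with $\lambda\in X$, let
\[
K_X=\{a\in X\cap\T^n_\lambda: X\cap\textstyle\bigcup a\in a\}.
\]
This is a filter on $X\cap\T^n_\lambda$. Call $X$ \emph{self-generic} if $K_X$ meets every dense set in $X$. The next lemma is standard (Larson [2004], Chapter 2). We recall the argument to show that it covers our version of $\T^2_\lambda$.

\begin{lemma}\label{tower}
Let $\lambda$ be supercompact.
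\begin{enumerate}
\item For $a\in\T^n_\lambda$ and suitable $\theta>\lambda$, stationarily many small $X\prec V_\theta$ are self-generic with $a\in K_X$.
\item If $K$ is generic, then $N$ is well-founded and closed under ${<}\lambda$-sequences in $V[K]$, and $i(\omega_n)=\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
For dense $D$, let $E_D$ be the set of small $X\prec V_\theta$ containing $\lambda$ which have no small $X'\sqsupseteq X$, $X'\prec V_\theta$, with $K_{X'}\cap D\ne\emptyset$. Suppose $E_D$ is stationary. Take a $|V_{\theta+2}|$-supercompactness embedding $j:V\to M$ for $\lambda$, and $d\in j(D)$ with $d\le E_D$. In $M$ choose a small $Y\prec j(V_\theta)$ which contains $d$ and $j(\lambda)$, is closed under $j\rest V_\theta$, and has $Y\cap\bigcup d\in d$. Then $X=Y\cap V_\theta\in E_D$. But $j(X)=j[X]\sqsubseteq Y$, so $j(X)\notin j(E_D)$, a contradiction.

Now take a small $Y\prec V_{\theta'}$, for a suitable $\theta'>\theta$, which contains $\theta,\lambda,a$ and a given function $F$, and has $Y\cap\bigcup a\in a$. For $D\in Y$ we have $Y\cap V_\theta\notin E_D$. So Lemma \ref{hull} gives a small $\sqsubseteq$-extension of $Y$ whose filter meets $D$. Repeating this $\omega_{n-1}$ times, with bookkeeping, proves (1).

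By (1), Lemma \ref{reflect} and pressing down, given fewer than $\lambda$ dense sets, densely many conditions force $K\cap V_\beta$ to meet all of them, for some $\beta<\lambda$. The regularity of $\lambda$ in $V[K]$, and the closure and well-foundedness of $N$, follow from this in the usual way. Every $V_\eta$ with $\eta<\lambda$ is small in $N$, so $i(\omega_n)\ge\lambda$. For $n=1$ this gives equality. For $n=2$, end-extending $\omega_1$ times at a measurable cardinal below $\lambda$ shows that densely many conditions consist of uncountable sets. So $i(\omega_1)<\lambda$, and equality follows again.
\end{proof}

\noindent\textbf{Correct filters.}
Let $\B\in X\prec V_\theta$. A filter $g$ on $X\cap\B$ is \emph{$X$-generic} if it meets all dense sets in $X$. Write $\bar X[g]$ for the extension of the transitive collapse of $X$ by the image of $g$. Call $g$ \emph{$n$-correct} if $\bar X[g]\le_nV$. Every $X$-generic filter is $1$-correct.

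We use $\MM$ in the following equivalent form (Woodin [1999]; see also Viale [2016a]). If $\B$ preserves stationary subsets of $\omega_1$, $\theta$ is suitable and $\B,y\in V_\theta$, then some $M\prec V_\theta$ of size $\omega_1$, with $\omega_1\cup\{\B,y\}\subseteq M$, carries a $2$-correct $M$-generic filter. The axiom implies $2^{\aleph_0}=|H(\omega_2)|=\aleph_2$. It can be forced by a poset of size $\lambda$ whenever $\lambda$ is supercompact (Foreman, Magidor and Shelah [1988]).

\medskip\noindent\textbf{Closed forcing.}
Let $\delta$ be regular and uncountable, and let $P$ be ${<}\delta$-closed.
\begin{enumerate}
\item[(C1)] (Silver) If $|H(\delta)|=\delta$, then $P$ does not change the truth of existential second-order statements about $H(\delta)$.
\item[(C2)] If $\nu\ge\delta$ and $|P|\le\nu=\nu^{<\delta}$, then $P\times\Coll(\delta,\nu)$ is forcing equivalent to $\Coll(\delta,\nu)$ (see Cummings [2010], Section 14).
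\end{enumerate}

\section{The tower extension is closed over its ultrapower}

Let $\lambda$ be supercompact and $\theta>\lambda$ suitable. Let $S_\theta$ be the poset of small $X\prec V_\theta$ with $\lambda\in X$, where $X'$ is stronger than $X$ if $X\sqsubseteq X'$. Taking unions shows that it is ${<}\omega_n$-closed.

\begin{theorem}\label{key}
Let $K\subseteq\T^n_\lambda$ be generic, with ultrapower $i:V\to N$. Then
\[
G_\theta=\{X\in i(S_\theta):X\sqsubseteq i[V_\theta]\}
\]
is $N$-generic for $i(S_\theta)$, and $V_\theta[K]\subseteq N[G_\theta]\subseteq V[K]$.
\end{theorem}

Here $\sqsubseteq$ refers to $i(\lambda)$.

\begin{proof}
If $Z$ is as in Lemma \ref{reflect}, then $i[Z]\in G_\theta$, because $Z\cap V_\lambda=V_\beta$. Every $X\in G_\theta$ is contained in such a set. Indeed, write $X=i(f)(i[V_\eta])$, where the values of $f$ are small subsets of $V_\theta$, and let $z$ be the union of these values. Then $|z|<\lambda$ and
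\begin{equation}\label{cover}
X\subseteq i(z)\cap i[V_\theta]=i[z].
\end{equation}
If $z\subseteq Z$, then $X\sqsubseteq i[Z]$. So $G_\theta$ is a filter.

Let $D=i(f)(i[V_\eta])$, where every value of $f$ is a dense open subset of $S_\theta$. Given $a\in\T^n_\lambda$, put
\[
E=\{X\in S_\theta:\ \eta,a\in X,\ \ X\cap\textstyle\bigcup a\in a,\ \ X\in f(X\cap V_\eta)\}.
\]
This set is stationary. Given $F$, choose a small $Y\prec V_{\theta'}$ containing $F,\theta,\lambda,\eta,a$, with $Y\cap\bigcup a\in a$. Extend $Y\cap V_\theta$ in $S_\theta$ to some $X\in f(Y\cap V_\eta)$. The intersections with $V_\eta$ and $\bigcup a$ are unchanged, so $X\in E$. By Lemma \ref{hull}, $X$ is closed under $F$.

Apply Lemma \ref{reflect} to $E$, with $z=V_\eta\cup\bigcup a$. Then $\bar E\le a$, and $\bar E$ forces $i[Z]\in D$. As $a$ was arbitrary, $G_\theta$ meets $D$.

Finally, $\bigcup G_\theta=i[V_\theta]$. Its transitive collapse gives $V_\theta$ and $i\rest V_\theta$, and then (\ref{seed}) gives $K$.
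\end{proof}

\section{How a tower absorbs further forcing}

A direct application of $\MM$ to a tower gives some generic filter over some submodel. We need that filter to be the submodel's own filter $K_X$. Theorem \ref{key} provides this.

In this section $m\le n$ belong to $\{1,2\}$, and \emph{$\MM$ is assumed if $n=2$}. Let $\lambda$ be supercompact and $\B=\T^m_\lambda*\dot R$. For a generic $g\subseteq\B$, let $i:V\to N$ be the ultrapower by its first coordinate. The notation $K_X$ refers to $\T^m_\lambda$.

\begin{lemma}\label{correct}
Suppose $p\in\B$ forces $N\le_nV[\dot g]$, and $\theta$ is suitable with $\B\in V_\theta$. Then stationarily many $X\prec V_\theta$ of size below $\omega_n$ carry an $n$-correct $X$-generic filter on $\B$ which contains $p$ and has first coordinate $K_X$.
\end{lemma}

\begin{proof}
For $n=1$, use Lemma \ref{tower}(1), and the countability of $X$ for the second coordinate.

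Let $n=2$, and fix $F:[V_\theta]^{<\omega}\to V_\theta$. Let $g=K*r$ be $V$-generic with $p\in g$. By elementarity it suffices to find in $N$ a model as required for $i(F)$, $i(\B)$ and $i(p)$.

Take a suitable $\theta'>\theta$, and let $G_{\theta'}$ be given by Theorem \ref{key} for $\T^m_\lambda$. Then $r$ is generic over $N[G_{\theta'}]$. Put $N^+=N[G_{\theta'}][r]$. Since $N^+\subseteq V[g]$, we have $N\le_2N^+$. So $N^+$ is a generic extension of $N$ by a poset $\C$ which, in $N$, preserves stationary subsets of $\omega_1$.

The sets $X=i[V_\theta]$ and $h=i[g]$ belong to $N^+$, and have these properties there.
\begin{enumerate}
\item[(a)] $i(\B)\in X\prec i(V_\theta)$, and $X$ is closed under $i(F)$.
\item[(b)] For $a\in X\cap i(\T^m_\lambda)$, the set $X\cap\bigcup a$ belongs to $N$ and has size at most $\omega_1$ there.
\item[(c)] $h$ is $X$-generic, contains $i(p)$, and has first coordinate $K_X$.
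\item[(d)] $\bar X[h]\le_2N^+$.
\end{enumerate}
The last part of (c) is (\ref{seed}). Clause (d) holds because $\bar X[h]=V_\theta[g]$ has the same subsets of $\omega_1$ as $N^+$. We may assume that $\C$ forces (a)--(d) about names $\dot X,\dot h$.

Apply $\MM$ in $N$. It gives an elementary submodel $M$ of size $\omega_1$, including $\omega_1$ and containing all these objects, and a $2$-correct $M$-generic $k\subseteq\C$. Let $X'$ be the set of $x\in M$ which some member of $k$ forces into $\dot X$. Define $h'$ from $\dot h$ in the same way. By genericity of $k$, (a) holds for $X'$, and $h'$ is an $X'$-generic filter containing $i(p)$.

Let $a\in X'\cap i(\T^m_\lambda)$. By (b), a member of $k$ forces $\dot X\cap\bigcup a=\check x$ for some $x\in M$ of size at most $\omega_1$. Then $x\subseteq M$, so $X'\cap\bigcup a=x$. Hence $a\in K_{X'}$ exactly when a member of $k$ forces $a\in K_{\dot X}$. By (c), the first coordinate of $h'$ is $K_{X'}$.

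The collapse of $M$ carries $X'$ and $h'$ onto the values of the collapsed names in $\bar M[k]$. So (d) gives $\bar X'[h']\le_2\bar M[k]\le_2N$, as required.
\end{proof}

\begin{lemma}[Absorption]\label{absorb}
Let $g=K*r$ be $V$-generic for $\B$, and suppose $N\le_nV[g]$. Let $\gamma$ be supercompact with $\B\in V_\gamma$. In any outer model of $V[g]$ in which $V_{\gamma+1}$ is countable, there is a $V$-generic $K'\subseteq\T^n_\gamma$ such that
\[
K\subseteq K'\qquad\text{and}\qquad V[g]\le_nV[K'].
\]
\end{lemma}

\begin{proof}
Fix $p\in g$ forcing $N\le_nV[\dot g]$, and a suitable $\theta<\gamma$ with $\B\in V_\theta$. For $p'\le p$, let $c_{p'}\in\T^n_\gamma$ be the stationary set given by Lemma \ref{correct}.

Suppose $c_{p'}\in K'$, where $K'$ is generic with ultrapower $i':V\to N'$. Then $i'[V_\theta]\in i'(c_{p'})$, and the collapse of $i'[V_\theta]$ is $V_\theta$. So $N'$ contains a $V$-generic $g'\subseteq\B$ with $p'\in g'$ and $V_\theta[g']\le_nN'$. By (\ref{seed}), its first coordinate is $K'\cap\T^m_\lambda$. When $n=2$, the models $N'$ and $V[K']$ have the same subsets of $\omega_1$, by Lemma \ref{tower}(2). So in either case $V[g']\le_nV[K']$.

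For each $p'$ choose a name for such a $g'$, and apply (R1) and (R2).
\end{proof}

When $m=n$ we have $N\le_nV[K]$. In that case the hypothesis of the lemma follows from $V[K]\le_nV[g]$.

\section{Two towers with a common extension}

Let $\delta$ be extendible, and let $G\subseteq\Coll(\omega,{<}\delta)$ be $V$-generic. For $e=0,1$, let $h_e\in V[G]$ be $V$-generic for $P_e\in V_\delta$, and put $W_e=V[h_e]$. If $n=2$, assume that both $W_e$ satisfy $\MM$. We use freely the fact that intermediate ZFC models of a set-generic extension are set-generic extensions of each other whenever one includes the other (Jech [2003], Chapter 15).

For supercompact $\alpha\le\delta$ with $P_e\in V_\alpha$, let $\A^e_\alpha=P_e*\dot\T^n_\alpha$, formed with names in $V_\alpha$. Then $\A^e_\alpha=\A^e_\delta\cap V_\alpha$. Such $\alpha$ are unbounded below $\delta$.

An \emph{$e$-stage of height $\alpha$}, for $\alpha<\delta$, is a $V$-generic filter on $\A^e_\alpha$ which lies in $V[G]$ and has first coordinate $h_e$. A \emph{state} is a pair $(s_0,s_1)$, where $s_e$ is an $e$-stage, such that
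\[
V[s_0]\le_nV[s_1]\qquad\text{or}\qquad V[s_1]\le_nV[s_0].
\]
States are ordered by coordinatewise inclusion. They form a poset of size at most $\delta$ in $V[G]$.

\begin{theorem}\label{common}
Every state extends, in a generic extension of $V[G]$, to a pair of $V$-generic filters $H_e=h_e*K_e\subseteq\A^e_\delta$ with the following property. Let $i_e:W_e\to N_e$ be the ultrapower by $K_e$, and let $U=V[H_0,H_1]$. For each $e$ and each suitable $\theta>\delta$ there is $G^e_\theta\in U$ such that:
\begin{enumerate}
\item $G^e_\theta$ is $N_e$-generic for a ${<}\delta$-closed poset of $N_e$ of rank below $i_e(\theta)+\omega$;
\item $U_\theta\subseteq N_e[G^e_\theta]$;
\item if $\theta<\theta'$, then $N_e[G^e_{\theta'}]$ is an extension of $N_e[G^e_\theta]$ by a ${<}\delta$-closed poset of rank below $i_e(\theta')+\omega$.
\end{enumerate}
\end{theorem}

The rest of the section is the proof. We force with the states over $V[G]$, below the given one, and let $H_e$ be the union of the $e$-stages in the generic filter.

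\subsection{The closed posets}

Fix $e$. Write $W=W_e$, and write $\A=\A^{1-e}_\delta$ for the poset of the \emph{other} side. In $W$ we regard $V$ as a predicate, and elementary submodels of $W_\theta=V_\theta[h_e]$ are taken with this predicate. Lemmas \ref{hull} and \ref{correct} apply to such submodels. In Lemma \ref{reflect} we take $\pi$ to be the lift of an embedding of $V$, so that $Z\cap V$ collapses to $V_{\bar\theta}$.

In $W$, let $Q_\theta$ consist of the pairs $(X,H)$ such that $X\prec W_\theta$ is small, $\delta,\A\in X$, and $H$ is an $(X\cap V)$-generic filter on $\A$ with
\[
\overline{X\cap V}[H]\le_nW.
\]
A pair $(X',H')$ is stronger than $(X,H)$ if $X\sqsubseteq X'$, with respect to $\delta$, and $H\subseteq H'$.

The union of a descending sequence of length below $\omega_n$ is a condition. Only correctness for $n=2$ needs comment. The inclusions induce elementary embeddings between the models $\overline{X_\xi\cap V}[H_\xi]$, and the model for the union is their direct limit. All the earlier models have the true $\omega_1$, so the embeddings fix $\omega_1$ and its subsets. Hence the limit has the true $\omega_1$, and each of its stationary subsets of $\omega_1$ is a stationary set of an earlier model.

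\subsection{The density argument}

\begin{claim}\label{dense}
Let $\eta<\delta$, and let $f\in W$ assign a dense open subset of $Q_\theta$ to each small subset of $W_\eta$. Let $z\in W$ be a subset of $W_\theta$ of size below $\delta$. Every state has an extension $(s'_0,s'_1)$ for which there is $Z\in W$ as follows:
\begin{enumerate}
\item $z\subseteq Z\prec W_\theta$, $|Z|<\delta$, and $Z\cap W_\delta=W_\beta$, where $\beta$ is the height of $s'_{1-e}$;
\item if $K\subseteq\T^n_\delta$ is $W$-generic with $s'_e\subseteq h_e*K$, and $i$ is its ultrapower map, then
\[
(i[Z],\,i[s'_{1-e}])\in i(f)(i[W_\eta]).
\]
\end{enumerate}
\end{claim}

\begin{proof}
Call the given $e$-stage $s$, and the other stage $t$. By the Absorption Lemma in $W$, we may extend $s$ so that $V[t]\le_nV[s]$. Write $s=h_e*K_\alpha$, and let $\alpha'$ be the height of $t$.

Next apply the Absorption Lemma in $W_{1-e}$, with $\gamma=\delta$. In some outer model there is a $V$-generic $H\subseteq\A$ with $t\subseteq H$ and $V[s]\le_nV[H]$. So $V[H]=W[K_\alpha*r]$, for a generic on some $\B=\T^n_\alpha*\dot R\in W_\theta$.

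Choose a $\T^n_\alpha$-name $\dot t\in W_\delta$ for $t$, and a $\B$-name $\dot H$ for $H$. Choose $p\in K_\alpha*r$ forcing the following: $\dot H$ is $V$-generic for $\A$, it includes $\dot t\subseteq V_{\alpha'}$, the whole extension is $V[\dot H]$, and the extension by the first coordinate is $\le_nV[\dot H]$. Let $a\in K_\alpha$ be the first coordinate of $p$.

Work in $W$. Let $K_X$ refer to $\T^n_\alpha$, and put
\[
t_X=\{q\in X\cap V_{\alpha'}:\text{some member of $K_X$ forces }q\in\dot t\}.
\]
For $a'\le a$, let $E(a')$ be the set of small $X\prec W_\theta$ containing $\delta,\eta,\alpha,\alpha',\dot t$ such that $X$ is self-generic for $\T^n_\alpha$, $a'\in K_X$, and
\begin{equation}\label{good}
(X,H_X)\in f(X\cap W_\eta)\quad\text{for some }H_X\supseteq t_X.
\end{equation}

We check that $E(a')$ is stationary. Let $F:[W_\theta]^{<\omega}\to W_\theta$ be given, and let $\theta'>\theta$ be suitable. Apply Lemma \ref{correct} to $p$, with its first coordinate strengthened to $a'$. We get a small $Y\prec W_{\theta'}$, containing $F$ and the objects above, and an $n$-correct $Y$-generic $g$ with first coordinate $K_Y$.

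Let $H^0$ be the set of $q\in Y$ which some member of $g$ forces into $\dot H$. By the choice of $p$, we have $t_Y\subseteq H^0$ and
\[
\overline{Y\cap V}[H^0]=\bar Y[g]\le_nW.
\]
So $(Y\cap W_\theta,H^0)\in Q_\theta$. Extend this condition to $(X,H^1)\in f(Y\cap W_\eta)$. The models $X$ and $Y$ have the same intersections with $W_\eta$, $W_{\alpha+1}$ and $W_{\alpha'}$. Hence $X$ is self-generic, $K_X=K_Y$ and $t_X=t_Y$. Thus $X\in E(a')$. By Lemma \ref{hull}, $X$ is closed under $F$.

For each $a'$, apply Lemma \ref{reflect} to $E(a')$, with $z$ enlarged to include $W_\eta$, $W_{\alpha+1}$ and $W_{\alpha'}$. We obtain $\pi,Z,\bar\theta,\bar E$ and a supercompact $\beta$. Choose a supercompact $\gamma$ between $\bar\theta$ and $\delta$. In $\T^n_\gamma$, the condition $\bar E$ forces that the trace of the generic filter on $\T^n_\alpha$ is $W$-generic and contains $a'$. By (R1) and (R2), for some $a'$, with its associated objects, there is in $V[G]$ a $W$-generic $K_\gamma\subseteq\T^n_\gamma$ such that
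\[
K_\alpha\subseteq K_\gamma\qquad\text{and}\qquad\bar E\in K_\gamma.
\]
Fix in $W$ a choice of witnesses $X\mapsto H_X$ for (\ref{good}), and define
\[
t'=\bigl\{q\in\A\cap V_\beta:\ \{\bar X\in\bar E:q\in H_{\pi[\bar X]}\}\in K_\gamma\bigr\}.
\]

Let $i:W\to N$ be the ultrapower by $K_\gamma$, or by any generic of height $\delta$ which includes $K_\gamma$. Then $i[Z]\in i(E(a'))$. The witness assigned to $i[Z]$ is a subset of $i[Z]\cap i(\A)=i[\A\cap V_\beta]$. By (\ref{seed}) it is exactly $i[t']$. Also $t_{i[Z]}=i[t]$ and $i[Z]\cap i(W_\eta)=i[W_\eta]$. So (\ref{good}) gives
\[
t\subseteq t'\qquad\text{and}\qquad (i[Z],i[t'])\in i(f)(i[W_\eta]).
\]

In particular this pair belongs to $i(Q_\theta)$. Collapsing it, we find that $t'$ is $V$-generic for $\A^{1-e}_\beta$ and that $V_{\bar\theta}[t']\le_nN$. For the ultrapower by $K_\gamma$ itself, this yields $V[t']\le_nW[K_\gamma]$. So $s'_e=h_e*K_\gamma$ and $s'_{1-e}=t'$ form the required state.
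\end{proof}

\subsection{The end of the proof}

Apply Claim \ref{dense} with $z$ containing a given dense set $D\subseteq\A$ from $V$. Then $D\cap V_\beta$ is dense in $\A^{1-e}_\beta$, so $s'_{1-e}$ meets it. Thus $H_{1-e}$ is $V$-generic. By symmetry, so is $H_e$.

Write $i:W\to N$ for $i_e$, and define
\[
G^e_\theta=\{(X,H)\in i(Q_\theta):\ X\sqsubseteq i[W_\theta],\ H\subseteq i[H_{1-e}]\}.
\]
For states in the generic filter, the pairs given by Claim \ref{dense} belong to this set, and $s'_{1-e}=H_{1-e}\cap Z$. By the covering argument (\ref{cover}), any two members of $G^e_\theta$ are extended by one of these pairs. So $G^e_\theta$ is a filter. By the Claim it meets every dense open set in $N$. Since $i(\omega_n)=\delta$, this proves (1).

The unions of the two coordinates of $G^e_\theta$ are $i[W_\theta]$ and $i[H_{1-e}]$. As in Theorem \ref{key}, $N[G^e_\theta]$ therefore contains $V_\theta$, $H_0$ and $H_1$. The pair $(H_0,H_1)$ was added to $V$ by a forcing of rank below $\delta+\omega$. So $U=V[g]$, where $g$ is the generic on the complete subalgebra generated by the values $\|q\in\dot H_0\|$ and $\|q\in\dot H_1\|$. This subalgebra lies in $V_\theta$, and $g$ is computed from it and $(H_0,H_1)$ by an absolute recursion. Hence $U_\theta=V_\theta[g]\subseteq N[G^e_\theta]$, which is (2).

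For (3), consider the conditions $(Y,H)\in Q_{\theta'}$ with $\theta\in Y$. The map
\[
(Y,H)\longmapsto(Y\cap W_\theta,H)
\]
sends them into $Q_\theta$, and it is a projection. Indeed, if $(X,H')$ extends $(Y\cap W_\theta,H)$, then $(Y(X),H')$ extends $(Y,H)$ and is mapped to $(X,H')$, by Lemma \ref{hull}. It is a condition because genericity and correctness depend only on the part of the model below $\theta$.

The filter $G^e_{\theta'}$ contains a condition whose model contains $i(\theta)$. Below that condition, the image of the projection under $i$ sends $G^e_{\theta'}$ into $G^e_\theta$. The quotient poset consists of the conditions which project into $G^e_\theta$. A descending sequence in it of length below $\delta$ belongs to $N$, by (1). The union of the sequence still projects into $G^e_\theta$, by the definition of that filter. So the quotient is ${<}\delta$-closed. This proves Theorem \ref{common}.\qed

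\section{The absoluteness theorems}

Fix extendible cardinals $\delta_1<\delta$ and an inaccessible $\kappa>\delta$. Call a formula $\varphi(x)$ \emph{relevant} if it is $\Sigma^2_1$, or if it has the form
\[
\Coll(\omega_2,{<}\kappa)\Vdash\text{``}L(\mathcal P(\R))\models\chi(x)\text{''}.
\]

\begin{theorem}\label{compare}
Let $W_0,W_1$ be models of $\MM$ which lie between $V$ and an extension of $V$ by a poset in $V_{\delta_1}$. In some generic extension there are elementary embeddings $i_e:W_e\to N_e$, fixing $\kappa$, such that $N_0$ and $N_1$ are transitive, have the same $H(\omega_2)$, and satisfy the same relevant formulas with parameters in it.

If $W_0=V$, and $K\in W_1$ is $V$-generic for $\T^1_\lambda$ with $\lambda<\delta_1$ supercompact, then $i_0$ can be chosen to factor through the ultrapower by $K$.
\end{theorem}

\begin{proof}
The two models may have different first uncountable cardinals, so we use Theorem \ref{common} twice.

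\emph{First take $n=1$ and height $\delta_1$.} Place both models in an extension by $\Coll(\omega,{<}\delta_1)$. Choose stages $s_0,s_1$, with $s_0=K$ if $K$ is given. Absorbing $V[s_0,s_1]$ into one side gives a state. Theorem \ref{common} yields filters $H'_e$, ultrapowers $N'_e$ and a model $U'$. Every set in $U'$ lies in a countably closed extension of $N'_e$. Therefore
\[
N'_e\le_2U'\qquad(e=0,1).
\]

\emph{Now take $n=2$ and height $\delta$.} Place $U'$ in an extension $V[G]$ by $\Coll(\omega,{<}\delta)$. The Absorption Lemma in $W_0$, with $m=1$, gives a $0$-stage $s_0\supseteq H'_0$ with $U'\le_2V[s_0]$. Then $N'_1\le_2V[s_0]$. So the same lemma in $W_1$ gives a $1$-stage $s_1\supseteq H'_1$ with $V[s_0]\le_2V[s_1]$. Apply Theorem \ref{common} to this state, and let $i_e$, $N_e$, $U$ be the result.

The embeddings fix $\kappa$, since it is inaccessible and above $\delta$. If $K$ was given, then $K\subseteq K_0$. Writing $i_K$ for its ultrapower map, the required elementary factor map is
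\[
i_K(f)(i_K[V_\eta])\longmapsto i_0(f)(i_0[V_\eta])\qquad(\eta<\lambda).
\]

By Theorem \ref{common}, $N_0$, $N_1$ and $U$ have the same ${<}\delta$-sequences of ordinals, and $\delta$ is $\omega_2$ in all three. So they have the same $H(\omega_2)$. A witness in $N_e$ to a $\Sigma^2_1$ formula belongs to $U$, and hence to some $N_{1-e}[G^{1-e}_\theta]$. By (C1), the formula holds in $N_{1-e}$.

For formulas of the second kind, let $J\subseteq\Coll(\delta,{<}\kappa)$ be $U$-generic. This poset is the same in all three models. Fix $e$ and drop it from the notation. Call $g\in U[J]$ an \emph{approximation} if, for some $\alpha<\kappa$ and some suitable $\theta$ between $\delta$ and $\kappa$, it is $N$-generic for $\Coll(\delta,{<}\alpha)$ and
\[
N[g]=N[G_\theta][J\rest\alpha].
\]

Given an approximation, let $\theta'$ be suitable with $\theta<\theta'<\kappa$. Let $\nu<\kappa$ be a sufficiently large cardinal with $\nu^{<\delta}=\nu$ in $N$. Since $J$ is generic over $N[G_{\theta'}]$, the model $N[G_{\theta'}][J\rest(\nu+1)]$ is an extension of $N[g]$ by a product. One factor is the ${<}\delta$-closed quotient of Theorem \ref{common}(3). The other is the part of the collapse with coordinates in $[\alpha,\nu]$. By (C2), the product is equivalent to its second factor. So $g$ extends to an approximation for $\theta'$ and $\nu+1$. The same argument, starting from $N$, gives a first approximation.

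In an extension where $\kappa$ is countable, form an increasing $\omega$-sequence of approximations whose ordinals $\theta$ and $\alpha$ are cofinal in $\kappa$. Its union $J'$ is $N$-generic for $\Coll(\delta,{<}\kappa)$, because each maximal antichain in $N$ has bounded support.

By the $\kappa$-chain condition and Theorem \ref{common}(2), the subsets of $\delta$ in $N[J']$ and those in $U[J]$ are the same: they are the subsets which appear in the models $N[g]$ of the sequence. The two models have the same reals, and $\delta$ many of them. So they have the same $L(\mathcal P(\R))$.

This holds for both values of $e$. As the collapse is weakly homogeneous, $N_0$ and $N_1$ force the same statements about $L(\mathcal P(\R))$ with parameters in their common $H(\omega_2)$.
\end{proof}

\subsection{The proofs of Theorem A and Theorem C(1)}

Suppose that $P_0,P_1\in V_{\delta_1}$ force $\MM$, and that conditions in them decide a relevant formula $\varphi(x)$ in opposite ways, where $x$ is a real of $V$. Take mutually generic filters through these conditions, and apply Theorem \ref{compare}. The embeddings fix $x$ and $\kappa$, so
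\[
W_0\models\varphi(x)\iff N_0\models\varphi(x)\iff N_1\models\varphi(x)\iff W_1\models\varphi(x),
\]
a contradiction. This is Theorem C(1). Theorem A follows by choosing $\delta_1$ above the two given posets.\qed

\subsection{The proofs of Theorem B and Theorem C(2)}

We use Woodin's tree production lemma (see Steel [2009], Section 4), in this form. Let $\lambda$ be a Woodin cardinal, and let $\psi(x,a)$ be a formula with a parameter $a$. Assume:
\begin{enumerate}
\item[(i)] if $g$ is generic for a poset of size below $\lambda$, and $h$ is $V[g]$-generic for a poset of size at most $\lambda$, then $V[g]$ and $V[g][h]$ agree on $\psi(x,a)$ for all reals $x\in V[g]$;
\item[(ii)] if $K\subseteq\T^1_\lambda$ is generic, with ultrapower $i_K:V\to M$, then for all reals $x\in V[K]$,
\[
M\models\psi(x,i_K(a))\iff V[K]\models\psi(x,a).
\]
\end{enumerate}
Then $\{x:\psi(x,a)\}$ is the projection of one of two trees whose projections are complementary in all extensions by posets of size below $\lambda$. That is, the set is ${<}\lambda$-universally Baire.

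Assume $\MM$ in $V$. Let $\varphi(x)$ be relevant, possibly with a further real parameter. Let $\psi(x)$ say:
\begin{center}
some poset in $V_{\delta_1}$ forces $\MM$ together with $\varphi(x)$.
\end{center}
By the preceding subsection, $\psi$ and $\varphi$ define the same set of reals in $V$. Let $\lambda<\delta_1$ be supercompact.

For (i), it is clear that $\psi(x)$ passes down from $V[g][h]$ to $V[g]$. Suppose it holds in $V[g]$. Force $\MM$ over $V[g][h]$, using a supercompact cardinal between $\lambda$ and $\delta_1$. The cardinals $\delta_1$ and $\delta$ are still extendible in $V[g]$. So the preceding subsection, applied there, shows that the new model satisfies $\varphi(x)$. Hence $V[g][h]\models\psi(x)$.

For (ii), note that $i_K$ fixes the parameters of $\psi$. By elementarity, $\psi$ and $\varphi$ are equivalent in $M$. Let $W_1$ be an extension of $V[K]$ by a poset of rank below $\delta_1$ which forces $\MM$. The preceding subsection, applied in $V[K]$, shows that $V[K]\models\psi(x)$ exactly when $W_1\models\varphi(x)$. Now apply Theorem \ref{compare} to $W_0=V$, $W_1$ and $K$. The factor map from $M$ to $N_0$ fixes all reals and $\kappa$. So
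\[
M\models\varphi(x)\iff N_0\models\varphi(x)\iff N_1\models\varphi(x)\iff W_1\models\varphi(x),
\]
and (ii) follows.

Thus $\{x:\varphi(x)\}$ is ${<}\delta_1$-universally Baire. It is universally Baire, because the failure of this property is $\Sigma_2$ and $V_{\delta_1}\prec_{\Sigma_2}V$. Since $\delta_1$ is a limit of Woodin cardinals, the set is determined, by the theorems of Martin, Steel and Woodin (see Steel [2009]). It also has the property of Baire, which no well-order of the reals has. This proves Theorem B.

Finally, $\Coll(\omega_2,{<}\kappa)$ is weakly homogeneous and adds no reals. So every set of reals mentioned in Theorem C(2) is defined in $V$ by a relevant formula. Its trees and winning strategies keep their properties in the extension, and Theorem C(2) follows.\qed

\section*{References}
\begin{description}
\item[\normalfont U. Abraham and S. Shelah, 1993.] A $\Delta^2_2$ well-order of the reals and incompactness of $L(Q^{MM})$. \emph{Ann. Pure Appl. Logic} 59, 1--32.
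\item[\normalfont D. Asper\'o, 2007.] Guessing and non-guessing of canonical functions. \emph{Ann. Pure Appl. Logic} 146, 150--179.
\item[\normalfont D. Asper\'o and R. Schindler, 2021.] Martin's Maximum$^{++}$ implies Woodin's axiom $(*)$. \emph{Ann. of Math.} 193, 793--835.
\item[\normalfont J. Cummings, 2010.] Iterated forcing and elementary embeddings. In \emph{Handbook of Set Theory}, Springer, 775--883.
\item[\normalfont M. Foreman, M. Magidor and S. Shelah, 1988.] Martin's Maximum, saturated ideals, and non-regular ultrafilters, Part I. \emph{Ann. of Math.} 127, 1--47.
\item[\normalfont T. Jech, 2003.] \emph{Set Theory}, third edition. Springer.
\item[\normalfont R. Ketchersid, P. B. Larson and J. Zapletal, 2010.] Regular embeddings of the stationary tower and Woodin's $\Sigma^2_2$ maximality theorem. \emph{J. Symbolic Logic} 75, 711--727.
\item[\normalfont P. Koellner and W. H. Woodin, 2009.] Incompatible $\Omega$-complete theories. \emph{J. Symbolic Logic} 74, 1155--1170.
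\item[\normalfont P. B. Larson, 2004.] \emph{The Stationary Tower: Notes on a Course by W. Hugh Woodin}. University Lecture Series 32, Amer. Math. Soc.
\item[\normalfont P. B. Larson, 2008.] Martin's Maximum and definability in $H(\aleph_2)$. \emph{Ann. Pure Appl. Logic} 156, 110--122.
\item[\normalfont M. Magidor, 1971.] On the role of supercompact and extendible cardinals in logic. \emph{Israel J. Math.} 10, 147--157.
\item[\normalfont J. R. Steel, 2009.] The derived model theorem. In \emph{Logic Colloquium 2006}, Cambridge University Press, 280--327.
\item[\normalfont M. Viale, 2016a.] Martin's maximum revisited. \emph{Arch. Math. Logic} 55, 295--317.
\item[\normalfont M. Viale, 2016b.] Category forcings, $\mathrm{MM}^{+++}$, and generic absoluteness for the theory of strong forcing axioms. \emph{J. Amer. Math. Soc.} 29, 675--728.
\item[\normalfont W. H. Woodin, 1999.] \emph{The Axiom of Determinacy, Forcing Axioms, and the Nonstationary Ideal}. De Gruyter.
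\item[\normalfont W. H. Woodin, 2002.] Beyond $\Sigma^2_1$ absoluteness. In \emph{Proceedings of the International Congress of Mathematicians, Beijing}, Vol.~I, 515--524.
\end{description}
\end{document}
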